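\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\arm}{\operatorname{arm}}
\newcommand{\leg}{\operatorname{leg}}

\title{Liouville Quantum Gravity on the Riemann sphere\\ for complex weights and complex central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

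\begin{document}
\maketitle

\begin{abstract}
We prove that the $n$-point correlation functions of Liouville Quantum Field Theory on the Riemann sphere extend meromorphically, jointly in the coupling constant and the weights, to $\{\Re\gamma>0\}\times\C^n$. This holds for every $n\geq3$ and all distinct insertion points. We determine the polar divisor, establish the reflection relation and the duality $\gamma\to4/\gamma$, and show that the domain is maximal. The main step is the convergence of the linear channel Virasoro conformal blocks in the whole unit polydisc for every central charge outside $]-\infty,1]$.
\end{abstract}

{\footnotesize
\noindent{\bf Key words or phrases:} Liouville Quantum Gravity, Seiberg bounds, analytic continuation, duality, conformal blocks, Nekrasov partition function.

\noindent{\bf MSC subject classifications:} 81T40, 60D05, 17B68, 32D15.}

\section{Introduction}

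Liouville Quantum Field Theory is a Conformal Field Theory with central charge $c=1+6Q^2$, where $Q=\frac2\gamma+\frac\gamma2$. Its correlation functions $\langle\prod_{i=1}^nV_{\alpha_i}(z_i)\rangle$ on the sphere were constructed by David, Kupiainen, Rhodes and Vargas \cite{DKRV} from Gaussian multiplicative chaos. Their main theorem \cite[Theorem 3.2]{DKRV} gives a non trivial limit for $\gamma\in]0,2[$ and real weights obeying the {\it Seiberg bounds}
\begin{equation}\label{seiberg}
\sum_{i=1}^n\alpha_i>2Q\quad\text{and}\quad\alpha_i<Q\ \ \text{for all }i.
\end{equation}
Physicists regard these restrictions as features of the path integral only. They expect the correlations to be meromorphic in all the $\alpha_i\in\C$, to obey a {\it reflection relation} under $\alpha_i\to2Q-\alpha_i$, and to make sense for every $c\notin]-\infty,1]$, with a {\it duality} under $\gamma\to4/\gamma$; see \cite{ZZ,Tes}. Analyticity in $\gamma$ and continuation beyond $\gamma=2$ are also the subject of \cite[Conjecture 1]{DKRV}.

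For $n=3$ all this can be read off the DOZZ formula, proved in \cite{KRV}. For $n\geq4$ the results known to us concern real $\gamma\in]0,2[$ and part of the space of weights. The unit volume correlations are holomorphic near an enlarged real Seiberg region \cite[Theorem 6.1]{KRV}, and Huang \cite{Huang} obtained a larger ``pencil region''. The state attached to a single insertion is entire in its weight and obeys the reflection relation \cite{BGKRV}, but this does not remove the divergence of the zero mode integral in a correlation function. The conformal bootstrap \cite{GKRV1,GKRV2} expresses the correlations as integrals of conformal blocks. Its recent global version \cite{BGKRX} allows complex weights subject to generalized Seiberg bounds. In these works the blocks are shown to converge for $c>25$ and almost every internal momentum in the spectrum. See also \cite{GRSS} for the torus, and the continuation of four-point blocks to complex momenta by the same authors, announced in the introduction of \cite{GKRV2}.

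For complex $c$, blocks have been studied through the AGT relation, by bounding Nekrasov sums term by term \cite{ABT,LF1,LF2}. On the sphere the strongest result is due to Le Floch \cite{LF2}. It gives a positive radius of convergence for generic weights and non real $\gamma^2$ (also for $\gamma^2<0$ if $n=4$). This radius depends on $\gamma$, and convergence in the unit polydisc is left open there.

In this paper we prove the expected statement for all $n$ (Theorem \ref{main}). Up to an explicit power of the cosmological constant, the correlation function is
$$
\prod_{\varepsilon\in\{\pm1\}^n}\Gamma_{\gamma/2}\Big(\tfrac12\Big((n-2)Q+\sum_i\varepsilon_i(Q-\alpha_i)\Big)\Big)
$$
times a function holomorphic on $\{\Re\gamma>0\}\times\C^n$, where $\Gamma_{\gamma/2}$ is the double Gamma function. All these poles occur, and the half plane cannot be enlarged. We also obtain the convergence of the blocks in the unit polydisc (Theorem \ref{blocks}).

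We take the bootstrap formula and the AGT relation as inputs. The new step is a bound on the coefficients of the blocks. For imaginary $\gamma$, a smoothed logarithm of each Nekrasov term equals an explicit function of the momenta minus a sum of squares, and this explicit function exactly balances the DOZZ constants. For other $\gamma$ we do not estimate individual terms. Their sum at a given level is rational in $\gamma$, and the Poisson--Jensen formula carries the bound from the imaginary axis into the half plane. The use of a quadratic energy for partitions goes back, in this context, to Nekrasov and Okounkov \cite{NO}. The observation that few factors of a Nekrasov term are small, so that bounded shifts are harmless, is in \cite[Section 2]{LF2}. Continuing the bootstrap integral by moving contours is the procedure proposed in \cite{ZZ,Tes}.

\section{Background}

Throughout, $\N=\{0,1,\dots\}$ and
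$$
b=\frac\gamma2,\qquad Q=b+\frac1b,\qquad p_i=Q-\alpha_i,\qquad\Delta(p)=\frac{Q^2-p^2}4,\qquad\HH=\{b\in\C:\Re b>0\}.
$$
As $b$ runs over $\HH$, the central charge covers $\C\setminus]-\infty,1]$. We write $\Lambda$ for the set of functions $b\mapsto kb+l/b$ with $k,l\in\N$. On compact subsets of $\HH$, the real part of $kb+l/b$ is at least a positive constant times $k+l$.

\subsection{Correlation functions}
Let $X$ be the Gaussian Free Field with covariance $\ln\frac{|x|_+|y|_+}{|x-y|}$, where $|x|_+=\max(|x|,1)$. Let $M_\gamma$ be its multiplicative chaos with respect to $|x|_+^{-4}dx$. Let ${\rm Conf}_n$ be the connected manifold of $n$-tuples of distinct points of $\C$. For $\gamma\in]0,2[$, $\mu>0$, $z\in{\rm Conf}_n$ and under \eqref{seiberg}, set $s=(\sum_i\alpha_i-2Q)/\gamma$ and
\begin{equation}\label{corr}
\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle=\frac{\Gamma(s)}{\gamma\mu^s}\prod_{i<j}|z_i-z_j|^{-\alpha_i\alpha_j}\,\E\Big[\Big(\int_\C\prod_i\frac{|x|_+^{\gamma\alpha_i}}{|x-z_i|^{\gamma\alpha_i}}M_\gamma(dx)\Big)^{-s}\Big].
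\end{equation}
This is the correlation function of \cite{DKRV} in the normalization of \cite{GKRV1}; the two differ by an elementary factor due to the background metric. It is symmetric in the pairs $(\alpha_i,z_i)$, and an insertion of weight $0$ may be erased. It is M\"obius covariant with conformal weights $\Delta(p_i)$ \cite[Theorem 3.5]{DKRV}, which defines insertions at $\infty$. For fixed $\gamma$ and $z$, it is holomorphic in $\alpha$ in a complex neighborhood of the convex set \eqref{seiberg} \cite[Theorem 6.1]{KRV}.

\subsection{Special functions}
We use the following classical properties of the double Gamma function \cite{Barnes}. The function $\Gamma_b(x)=\Gamma_{1/b}(x)$ is meromorphic on $\HH\times\C$. It has no zeros, and its poles are simple and lie along the hypersurfaces $x=-\omega$, $\omega\in\Lambda$. For $b$ in a compact subset of $\HH$, bounded real $a$ and $y\to\pm\infty$, Stirling's formula reads
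\begin{equation}\label{stirling}
\ln|\Gamma_b(a+\ii y)|=h(y)+O(|y|\ln|y|),\qquad h(y):=\tfrac12y^2\ln|y|-\tfrac34y^2 .
\end{equation}
The function $\Upsilon(x)=1/(\Gamma_b(x)\Gamma_b(Q-x))$ is holomorphic, and vanishes in particular along $x=\pm\omega$ for $\omega\in Q+\Lambda$. Set
$$
v(x,p,x')=\prod_{\pm,\pm,\pm}\Gamma_b\Big(\frac{Q\pm x\pm p\pm x'}2\Big),\qquad\hat\mu=\pi\mu\,\frac{\Gamma(b^2)}{\Gamma(1-b^2)}\,b^{2-2b^2}.
$$
The DOZZ formula \cite{KRV} states that
\begin{equation}\label{dozz}
\langle V_{\alpha_1}(0)V_{\alpha_2}(1)V_{\alpha_3}(\infty)\rangle=\tfrac12\hat\mu^{-s}\,\Upsilon'(0)\prod_{i=1}^3\Upsilon(\alpha_i)\;v(p_1,p_2,p_3).
\end{equation}

\subsection{Conformal blocks and the bootstrap}
Let $n\geq4$ and $m=n-3$. We call a configuration {\it ordered} if, after the M\"obius map sending $(z_1,z_{n-1},z_n)$ to $(0,1,\infty)$, it satisfies $0<|z_2|<\dots<|z_{n-1}|=1$. In this normalization $q_j=z_{j+1}/z_{j+2}$, $1\leq j\leq m$, lies in the unit disk. We introduce internal variables $x_1,\dots,x_m$ and put $x_0=p_1$, $x_{m+1}=p_n$.

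The linear channel block with external weights $\Delta(p_i)$ and internal weights $\Delta(x_j)$ is the formal series $\cF(q)=\sum_{N\in\N^m}\cF_Nq^N$, with $\cF_0=1$. The coefficient $\cF_N$ is a contraction of three-point matrix elements, which are polynomials in $c$ and the weights, with the inverse Gram matrices at level $N_j$ of the Verma modules of weight $\Delta(x_j)$. Define
\begin{equation}\label{integrand}
f=\cF(q)\cF(\tilde q)\prod_{j=0}^mv(x_j,p_{j+2},x_{j+1})\prod_{j=1}^m\Upsilon(x_j)\Upsilon(-x_j)\,(q_j\tilde q_j)^{\Delta(x_j)-\sum_{i\leq j+1}\Delta(p_i)} .
\end{equation}
We use the bootstrap theorem of \cite[Theorem 1.1]{GKRV1} for $n=4$, and of \cite[Theorem 8.5 and its specialization to the sphere]{GKRV2} in general. With the DOZZ constants written out, it states that for $\gamma\in]0,2[$, $\alpha_i\in]Q/2,Q[$ and a normalized ordered configuration,
\begin{equation}\label{boot}
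\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle=\kappa_n\,\hat\mu^{-s}\,\Upsilon'(0)^{n-2}\prod_{i=1}^n\Upsilon(\alpha_i)\int_{\R^m}f\big|_{x=\ii y,\ \tilde q=\bar q}\;dy ,
\end{equation}
where $\kappa_n>0$ depends only on $n$.

\subsection{The AGT relation}
For a partition $\lambda$ with transpose $\lambda'$ and any box $\square=(r,r')$, let $\arm_\lambda(\square)=\lambda_r-r'$ and $\leg_\lambda(\square)=\lambda'_{r'}-r$. To two partitions attach the multiset
\begin{align*}
W(\lambda,\nu)={}&\big\{b(\leg_\nu(\square)+1)-b^{-1}\arm_\lambda(\square):\square\in\lambda\big\}\\
&\cup\big\{-b\leg_\lambda(\square)+b^{-1}(\arm_\nu(\square)+1):\square\in\nu\big\}.
\end{align*}
For pairs of partitions $\vec\lambda=(\lambda^+,\lambda^-)$ and $\vec\nu=(\nu^+,\nu^-)$, set
$$
\mathcal N(\alpha|x',\vec\nu;x,\vec\lambda)=\prod_{\sigma,\tau=\pm}\ \prod_{w\in W(\lambda^\sigma,\nu^\tau)}\Big(w+\frac{\tau x'-\sigma x-\alpha}2\Big).
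$$
The relation conjectured in \cite{AGT} and proved in \cite{AFLT} (see also \cite{Neg}) is the identity of formal series
\begin{equation}\label{agt}
\cF(q)\prod_{1\leq k\leq l\leq m}(1-q_k\cdots q_l)^{\alpha_{k+1}(Q-\alpha_{l+2}/2)}=\sum_{N\in\N^m}Z_Nq^N,
\end{equation}
where, with $\vec\lambda_0$ and $\vec\lambda_{m+1}$ empty,
\begin{equation}\label{nek}
Z_N=\sum_{|\vec\lambda_1|=N_1,\dots,|\vec\lambda_m|=N_m}\frac{\prod_{j=0}^m\mathcal N(\alpha_{j+2}|x_j,\vec\lambda_j;x_{j+1},\vec\lambda_{j+1})}{\prod_{j=1}^m\mathcal N(0|x_j,\vec\lambda_j;x_j,\vec\lambda_j)} .
\end{equation}
The coefficients are rational functions of $(b,p,x)$. We also need the character formula \cite{NY,CO}. If $T^w=T_1^kT_2^l$ for $w=kb+l/b$, if $V_\lambda=\sum_{(r,r')\in\lambda}T_1^{r-1}T_2^{r'-1}$, and if a bar inverts $T_1$ and $T_2$, then
\begin{equation}\label{char}
\sum_{w\in W(\lambda,\nu)}T^w=\overline V_\lambda+T_1T_2V_\nu-(1-T_1)(1-T_2)\overline V_\lambda V_\nu .
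\end{equation}

\section{Continuation of the correlation functions}

Our main result is the following.

\begin{theorem}{\bf (Liouville correlations for complex parameters)}\label{main}
Let $n\geq3$. There is a unique function $H_n(b,\alpha;z)$, holomorphic in $(b,\alpha)\in\HH\times\C^n$ and real analytic in $z\in{\rm Conf}_n$, such that
$$
G_n(b,\alpha;z):=H_n(b,\alpha;z)\prod_{\varepsilon\in\{\pm1\}^n}\Gamma_b\Big(\frac{(n-2)Q+\sum_i\varepsilon_i(Q-\alpha_i)}2\Big)
$$
satisfies $\langle\prod_iV_{\alpha_i}(z_i)\rangle=\hat\mu^{-s}G_n(\gamma/2,\alpha;z)$ whenever $\gamma\in]0,2[$ and \eqref{seiberg} holds. Moreover:
\begin{enumerate}
\item $G_n$ is M\"obius covariant and symmetric in the pairs $(\alpha_i,z_i)$.
\item {\bf (Reflection and duality)} $G_n/\prod_i\Upsilon(\alpha_i)$ is invariant under each map $\alpha_i\to2Q-\alpha_i$, and $G_n(b,\alpha;z)=G_n(1/b,\alpha;z)$.
\item {\bf (Poles)} Each hypersurface
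\begin{equation}\label{poles}
\sum_i\varepsilon_i(Q-\alpha_i)=(n-2)Q+k\gamma+\frac{4l}\gamma,\qquad\varepsilon\in\{\pm1\}^n,\quad k,l\in\N,
\end{equation}
is a simple pole of $G_n$, whose residue does not vanish for all $z$.
\item {\bf (Maximality)} For no $z$ does $G_n(\cdot,\cdot;z)$ extend meromorphically to $\Omega\times\C^n$ with $\Omega\supsetneq\HH$ open and connected.
\end{enumerate}
\end{theorem}

For $n=3$, everything except item 4 is immediate from \eqref{dozz}. For $n\geq4$ the proof rests on an estimate for the blocks. For $y,y'\in\R$ set
\begin{equation}\label{defE}
E(y,y')=h(y)+h(y')-2h\Big(\frac{y+y'}2\Big)-2h\Big(\frac{y-y'}2\Big),
\end{equation}
and for $y\in\R^m$ set $\cE(y)=\sum_{j=0}^mE(y_j,y_{j+1})$, with the convention $y_0=y_{m+1}=0$.

\begin{theorem}{\bf (Convergence of the conformal blocks)}\label{blocks}
For all $b\in\HH$, $p\in\C^n$ and $x_j\notin\pm(Q+\Lambda)$, the series $\cF(q)$ converges in the polydisc $\{|q_j|<1\}$. More precisely, let $b,p,q$ range over compact subsets of $\HH$, $\C^n$ and the polydisc, and let $R>0$. There is a product $D$ of finitely many distinct factors $x_j\pm\omega$, $\omega\in Q+\Lambda$, such that $D\cF$ is holomorphic in $(b,p,x,q)$ for $|\Re x_j|\leq R$, and there, for every $\epsilon>0$,
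\begin{equation}\label{blockbound}
|D\cF|\leq C_\epsilon\exp\big(\cE(\Im x)+\epsilon|\Im x|^2\big).
\end{equation}
\end{theorem}

We prove Theorem \ref{blocks} in Section \ref{sec:blocks}, and now deduce Theorem \ref{main} from it.

\subsection{The bootstrap integral}
Fix $q^0$ with $0<|q^0_j|<1$ and let $(q,\tilde q)$ vary in a small polydisc $U$ around $(q^0,\overline{q^0})$. All functions below depend holomorphically on $(q,\tilde q)\in U$, and all bounds are uniform there.

A {\it wall} is a hypersurface $\varphi=kb+l/b$, where $k,l\in\Z$ and $\varphi$ is a non zero linear form in $(p,x)$ with integer coefficients. A {\it generic} point of a wall is one outside a countable union of proper analytic subsets; in particular it lies on no other wall. A {\it box} is a region where $b$ lies in a relatively compact open subset of $\HH$, and $|p_i|<R$, $|\Re x_j|<R$.

We call a meromorphic function $g$ of $b\in\HH$, $p$ and some of the $x_j$ {\it admissible} if on each box there is a finite product $D$ of equations of walls such that $Dg$ is holomorphic and
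$$|Dg|\leq Ce^{-\delta|\Im x|^2}\quad\text{for some }C,\delta>0.$$
We may always take for $D$ the product of the equations of the polar walls meeting the box, raised to their exact orders. Indeed, by the maximum principle on a larger box, removing a superfluous factor preserves the bound.

The {\it core} is the connected open set where all $|\Re p_i|$ and $|\Re x_j|$ are less than $\Re Q/(2n)$.

\begin{lemma}\label{adm}
The function $f$ in \eqref{integrand} is admissible and even in each $p_i$ and each $x_j$. Its poles are simple and are among those of the factors $v$. In particular it is holomorphic on the core.
\end{lemma}

\noindent{\it Proof.} Evenness is clear, because $\cF$ depends only on $c$ and the conformal weights. The products $\cF(q)\prod_j\Upsilon(x_j)$ and $\cF(\tilde q)\prod_j\Upsilon(-x_j)$ are holomorphic, since the zeros of $\Upsilon$ cancel the factors of $D$ in Theorem \ref{blocks}. This gives the claim about poles.

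Work in a box, write $y=\Im x$, and clear the finitely many polar walls of the factors $v$. By \eqref{stirling}, up to errors $O((1+|y|)\ln(2+|y|))$, the logarithm of the modulus of $v(x_j,p_{j+2},x_{j+1})$ is at most $4h(\frac{y_j+y_{j+1}}2)+4h(\frac{y_j-y_{j+1}}2)$. That of $\Upsilon(x_j)\Upsilon(-x_j)$, divided by the relevant factors of $D$, is at most $-4h(y_j)$. These terms add up to $-2\cE(y)$. By \eqref{blockbound} the two blocks contribute at most $2\cE(y)+2\epsilon|y|^2+C_\epsilon$. The powers of $q_j\tilde q_j$ contribute $\frac14\sum_jy_j^2\ln|q_j\tilde q_j|+O(1+|y|)$. Since $|q_j\tilde q_j|$ stays below $1$, it suffices to take $\epsilon$ small.\qed

\medskip
On the core, let $f_j$ be the integral of $f$ over $x_1,\dots,x_{j-1}\in\ii\R$, with measure $dy_1\cdots dy_{j-1}$. Thus $f_1=f$, and $I:=f_{m+1}$ is the integral in \eqref{boot}.

\begin{lemma}\label{walls}
For $1\leq j\leq m+1$, $f_j$ extends to an admissible function. Each of its polar walls is of one of the following types.
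\begin{itemize}
\item[(A)] A wall whose linear form involves only $p_1,\dots,p_{j+1}$.
\item[(B)] A wall $x_j=\pm(\varepsilon_kp_k+\dots+\varepsilon_{j+1}p_{j+1}+\omega)$ with $1\leq k\leq j+2$, $\varepsilon_i=\pm1$ and $\omega\in Q+\Lambda$. If $k=1$, then $\omega\in jQ+2\Lambda$. If $k=1$, or if the sum is empty ($k=j+2$), the pole is simple.
\item[(C)] A simple pole $x_i=\pm(\pm p_{i+2}\pm x_{i+1}+\omega)$, with $\omega\in Q+2\Lambda$ and $j\leq i\leq m$.
\end{itemize}
\end{lemma}

\noindent{\it Proof.} For $j=1$ this is Lemma \ref{adm}. Assume it for some $j\leq m$. The polar walls involving $x_j$ are those of type (B) and those of type (C) with $i=j$. They have the form $x_j=\pm u$ required in Lemma \ref{contour} of the appendix. Hence $f_{j+1}$ is admissible, and its new polar walls are of the form $u+u'=0$. There are three cases.

Two poles of type (B) give a wall of type (A). A pole of type (B) and one of type (C) give a wall of type (B) at step $j+1$, with the same $k$; if $k=1$ its constant lies in $(j+1)Q+2\Lambda$. Two poles of type (C) give, after division by $2$, one of
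$$p_{j+2}=\pm\omega,\qquad x_{j+1}=\pm\omega,\qquad x_{j+1}=\pm p_{j+2}\pm\omega,\qquad\text{with }\omega\in Q+\Lambda .$$
These are of type (A) or (B) at step $j+1$. No new wall involves $x_{j+2}$, so the poles of type (C) with $i>j$ remain at most simple.

It remains to check simplicity along a wall $S$ of type (B) at step $j+1$, with $k=1$ or with an empty sum. Such a wall is not polar for $f_j$. Two distinct poles in $x_j$ meet at a generic point of $S$ only if their difference is a multiple of the equation of $S$. If $k=1$, this difference involves both $p_1$ and $x_{j+1}$. So one pole is of type (B) with $k=1$ and the other is of type (C). If the sum is empty, both poles are of type (C), with opposite coefficients of $x_{j+1}$. In either case the two poles are simple and no three poles can meet. Lemma \ref{contour}(ii) concludes.\qed

\subsection{Proof of Theorem \ref{main}}

{\it Step 1: ordered configurations.} Let $n\geq4$. For a normalized ordered configuration define
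\begin{equation}\label{defG}
G_n=\kappa_n\Upsilon'(0)^{n-2}\prod_i\Upsilon(\alpha_i)\;I\big|_{\tilde q=\bar q},
\end{equation}
and extend this to all ordered configurations by M\"obius covariance. The covariance factors are non vanishing, holomorphic in $(b,p)$ and real analytic in $z$. So near each ordered configuration, $G_n$ is meromorphic on $\HH\times\C^n$ times a complex neighborhood of $(z,\bar z)$, and its poles lie on a locally finite family of walls.

By \eqref{boot}, $\hat\mu^{-s}G_n$ equals \eqref{corr} for $b\in]0,1[$ and small positive $p_i$. Since \eqref{corr} is analytic in $\alpha$, equality holds on the whole set \eqref{seiberg}.

Apply Lemma \ref{walls} with $j=m+1$, so that $x_j=p_n$ and $p_{j+1}=p_{n-1}$. The only polar walls of $I$ involving $p_n$ but not $p_{n-1}$ are simple poles $p_n=\pm\omega$, $\omega\in Q+\Lambda$. They are cancelled by the factor $\Upsilon(\alpha_n)=\Upsilon(p_n)$. Therefore, on ordered configurations:
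\begin{itemize}
\item[(P1)] no polar wall of $G_n$ involves $p_n$ without involving $p_{n-1}$;
\item[(P2)] a polar wall of $G_n$ involving all the $p_i$ is of the form \eqref{poles}, and the pole is simple.
\end{itemize}

\noindent{\it Step 2: all configurations.} Let $z\in{\rm Conf}_n$. Choose a new point $z_{n+1}$ such that the numbers $|z_i-z_1|/|z_i-z_{n+1}|$, $2\leq i\leq n$, are distinct. This only excludes finitely many circles and lines. After relabeling $z_2,\dots,z_n$, the configuration of $n+1$ points is ordered.

By (P1), no polar wall of $G_{n+1}$ involves $p_{n+1}$ alone. So $G_{n+1}$ can be restricted to $p_{n+1}=Q$, that is $\alpha_{n+1}=0$, and the poles of the restriction again lie on a locally finite family of walls. Since a weight $0$ can be erased in \eqref{corr}, this restriction is a meromorphic continuation of $\hat\mu^s\langle\prod_{i\leq n}V_{\alpha_i}(z_i)\rangle$ for all configurations near $z$.

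For fixed $z$ such a continuation is unique, because the original parameters fill an open subset of $\R^{n+1}$. The local definitions thus glue to a function $G_n$ on $\HH\times\C^n\times{\rm Conf}_n$. Uniqueness also gives item 1.

\medskip\noindent{\it Step 3: removal of the other walls.} Let $S$ be a wall. Near a generic point of $S$, expand $G_n$ in powers of the equation of $S$. By Cauchy's formula the Laurent coefficients are real analytic on ${\rm Conf}_n$. A coefficient that vanishes on a non empty open set of configurations therefore vanishes on all of them.

Suppose that $S$ involves $p_i$ but not $p_j$. Relabel the points so that $i$ comes last and $j$ next to last, and apply (P1) on the corresponding open set of ordered configurations. It shows that $S$ is not polar for any $z$. If $S$ involves all the $p_i$, apply (P2) in the same way. Hence the only possible poles are simple ones along \eqref{poles}. These are exactly the poles of the product of double Gamma functions in the theorem, so $H_n$ is holomorphic.

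\medskip\noindent{\it Step 4: symmetries.} On the core, $I$ is even in each $p_i$ and invariant under $b\to1/b$, because $f$ is. By \eqref{defG}, item 2 holds on the core for ordered configurations. It holds everywhere by analytic continuation in $(b,p)$ and in $z$.

\medskip\noindent{\it Step 5: the poles occur.} By reflection it suffices to show that $I$ has a pole along $S_{m+1}(\omega)$ for every $\omega\in\Lambda$, where
$$S_j(\omega):\quad x_j=p_1+\dots+p_{j+1}-jQ-2\omega .$$
At a generic point of $S_{j+1}(\omega)$, the contour for $x_j$ is pinched by the pairs
$$x_j\in S_j(\omega'),\qquad x_j=x_{j+1}-p_{j+2}+Q+2\omega_j,\qquad\text{with }\omega'+\omega_j=\omega,$$
and by their images under $x_j\to-x_j$. As $f_j$ is even in $x_j$, a pair and its image contribute equally to the polar part in Lemma \ref{contour}(ii). By induction, the residue of $I$ along $S_{m+1}(\omega)$ is a finite sum, over the decompositions $\omega=\omega_0+\dots+\omega_m$ in $\Lambda$, of terms
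$$
C(\omega_0,\dots,\omega_m)\,\cF(q)\cF(\tilde q)\prod_{j=1}^m(q_j\tilde q_j)^{\Delta(x_j)-\sum_{i\leq j+1}\Delta(p_i)},\qquad x_j\in S_j(\omega_0+\dots+\omega_{j-1}).
$$
Each constant $C$ is a non zero numerical multiple of a product of values and residues of $\Gamma_b$ and of values $\Upsilon(\pm x_j)$. It is therefore non zero at a generic point. For two different decompositions, some difference of the exponents $\Delta(x_j)$ is non constant on the wall, hence generically not an integer. The terms then have distinct monodromies around $q_j=0$, so their sum is not identically zero. This proves item 3.

\medskip\noindent{\it Step 6: maximality.} Let $n\geq3$. A set $\Omega$ as in item 4 contains a point $b_0\in\ii\R\setminus\{0\}$. The subspace $\alpha_4=\dots=\alpha_n=0$ is not contained in the polar set, and on it $G_n$ restricts to $G_3$. So $G_3$ would extend meromorphically to $\Omega\times\C^3$. By \eqref{dozz} it has poles along $p_1+p_2+p_3=Q+2(kb+l/b)$ for all $k,l\in\N$. Infinitely many pairs $(k,l)$ satisfy $|kb_0+l/b_0|\leq|b_0|$. Infinitely many distinct polar hypersurfaces would then meet one compact set, which is impossible.\qed

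\subsection{Crossing symmetry and duality}
The proof shows that \eqref{defG}, with $I$ a convergent integral over $\R^m$, holds for all $b\in\HH$ on the core. Together with item 1 this gives:

\begin{corollary}{\bf (Crossing symmetry)}
Let $b\in\HH$ and $|\Re(Q-\alpha_i)|<\Re Q/(2n)$. The bootstrap integrals associated with two labelings of the points converge and define the same correlation function at every configuration that is ordered for both labelings.
\end{corollary}

\begin{corollary}{\bf (Analyticity in $\gamma$)}\label{gamma}
On the set of real $(\gamma,\alpha)$ with $\gamma\in]0,2[$ satisfying \eqref{seiberg}, the function
$$\Big(\frac{4\Gamma(1-\gamma^2/4)}{\gamma^2}\Big)^{-s}\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle$$
is real analytic. It extends analytically to all $(\gamma,\alpha)$ with $\gamma>0$ satisfying \eqref{seiberg}.
\end{corollary}

\noindent{\it Proof.} This function equals $(\pi\mu\Gamma(b^2)b^{-2b^2})^{-s}G_n(b,\alpha;z)$. Under \eqref{seiberg} we have $\sum_i|p_i|<(n-2)Q$, so no pole \eqref{poles} is met.\qed

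\medskip
This proves the analyticity and continuation assertions of \cite[Conjecture 1]{DKRV}. By item 2, the continuation at $\gamma>2$ is the correlation function at $4/\gamma$ times an explicit factor.

\begin{remark}
Among the poles \eqref{poles} are $2Q-\sum_i\alpha_i=4/\gamma$ and $2Q-\sum_i\alpha_i=2(Q-\alpha_j)$. These are the thresholds found in \cite[Lemma 3.10]{DKRV} for the existence of the unit volume measure.
\end{remark}

\section{Growth of the conformal blocks}\label{sec:blocks}

We now prove Theorem \ref{blocks}. Fix compact sets for $b$ and $p$, and $R>0$. Constants $C$ depend only on these data and on $n$.

\begin{proposition}\label{coef}
There is a product $D$ as in Theorem \ref{blocks} such that, for all $N\in\N^m$, $DZ_N$ is holomorphic for $|\Re x_j|\leq R$, and there
$$\ln|DZ_N|\leq\cE(\Im x)+CK^{3/4}\ln K,\qquad K:=2+\sum_jN_j+|\Im x|^2 .$$
\end{proposition}

\noindent{\it Proof of Theorem \ref{blocks}.} For every $\epsilon>0$ we have $CK^{3/4}\ln K\leq\epsilon K+C_\epsilon$. So $\sum_NDZ_Nq^N$ converges uniformly on compact sets and obeys \eqref{blockbound}. The prefactor in \eqref{agt} is holomorphic and non vanishing in the polydisc, and does not depend on $x$.\qed

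\medskip
The proof of the proposition has three parts. We locate the poles of $Z_N$, we bound $Z_N$ for imaginary $b$, and we pass to $\HH$.

\subsection{Poles of the coefficients}
\begin{lemma}\label{kac}
The function
$$Z_N\prod_{j=1}^m\ \prod_{k,l\geq1,\ kl\leq N_j}\big(x_j^2-(kb+l/b)^2\big)$$
is holomorphic on $\HH\times\C^n\times\C^m$.
\end{lemma}

\noindent{\it Proof.} This is a standard consequence of the Kac formula \cite{KR}. The Gram determinant at level $r$ is a non zero constant times $\prod_{kl\leq r}(\Delta-\Delta_{k,l})^{P(r-kl)}$, where $k,l\geq1$, $\Delta_{k,l}=\Delta(kb+l/b)$ and $P$ counts partitions. For $b^2\notin\mathbb Q$ the $\Delta_{k,l}$ are distinct. At $\Delta=\Delta_{k,l}$ there is then a singular vector of level $kl$, whose descendants span a subspace of dimension $P(r-kl)$ in the kernel of the Gram matrix. So the corank is at least the order of vanishing of the determinant. By the Smith normal form, the inverse matrix has at most a simple pole.

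Thus the inverse matrix times $\prod_{kl\leq r}(\Delta-\Delta_{k,l})$ has no polar hypersurface, and is holomorphic in $(b,\Delta)$. This proves the claim for $\cF_N$. By \eqref{agt}, $Z_N$ is a linear combination of the $\cF_{N'}$ with $N'_j\leq N_j$, with holomorphic coefficients.\qed

\subsection{A quadratic identity for imaginary $b$}
Let $b=\ii\beta$ with $\beta\in\R\setminus\{0\}$, and put $L=|\beta|+1/|\beta|$. The multiset $W_\beta(\lambda,\nu):=-\ii\,W(\lambda,\nu)$ is real. Let $\vartheta$ be the law of $\beta\xi_1+\xi_2/\beta$, where $\xi_1,\xi_2$ are independent and uniform on $[-\frac12,\frac12]$. Its density is at most $1$ and its Fourier transform is
$$\hat\vartheta(\xi)=4\xi^{-2}\sin(\xi\beta/2)\sin(\xi/(2\beta)).$$
With $a=\frac12(\beta-1/\beta)$, define the smoothed logarithm
\begin{equation}\label{ell}
\ell(u)=\int\ln|u-a+u'|\,\vartheta(du')=\int_0^\infty\Big(e^{-\xi}-\hat\vartheta(\xi)\cos\big(\xi(u-a)\big)\Big)\frac{d\xi}\xi .
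\end{equation}
The last integral converges absolutely. For real $y,y'$ put
$$\cL(y',\vec\nu;y,\vec\lambda)=\sum_{\sigma,\tau=\pm}\ \sum_{w\in W_\beta(\lambda^\sigma,\nu^\tau)}\ell\Big(w+\frac{\tau y'-\sigma y}2\Big).$$

\begin{lemma}\label{square}
We have $E\geq0$, and for all $\beta,y,y',\vec\lambda,\vec\nu$,
$$\cL(y',\vec\nu;y,\vec\lambda)-\tfrac12\cL(y,\vec\lambda;y,\vec\lambda)-\tfrac12\cL(y',\vec\nu;y',\vec\nu)\leq E(y,y').$$
\end{lemma}

\noindent{\it Proof.} Take $T_1=e^{\ii\xi\beta}$ and $T_2=e^{-\ii\xi/\beta}$ in \eqref{char}, and set $S_\lambda=1-(1-T_1)(1-T_2)V_\lambda$. Multiplying \eqref{char} by $(1-\overline T_1)(1-\overline T_2)=\xi^2\hat\vartheta(\xi)e^{-\ii\xi a}$ gives
$$\xi^2\hat\vartheta(\xi)\sum_{w\in W_\beta(\lambda,\nu)}e^{\ii\xi(w-a)}=1-\overline S_\lambda S_\nu .$$
Let $A=2\cos(\xi y/2)$ and $S=\sum_\sigma e^{\ii\xi\sigma y/2}S_{\lambda^\sigma}$, and define $A',S'$ in the same way from $y',\vec\nu$. Summing over $\sigma,\tau$, we get
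$$\xi^2\hat\vartheta(\xi)\sum_u\cos\big(\xi(u-a)\big)=AA'-\Re(\overline SS'),$$
where $u$ runs over the arguments of $\ell$ in $\cL(y',\vec\nu;y,\vec\lambda)$. There are $2|\vec\lambda|+2|\vec\nu|$ of these. So the terms $e^{-\xi}$ from \eqref{ell} cancel in the left hand side of the lemma, which is therefore equal to
$$\frac12\int_0^\infty\big((A-A')^2-|S-S'|^2\big)\frac{d\xi}{\xi^3}\ \leq\ \frac12\int_0^\infty(A-A')^2\frac{d\xi}{\xi^3}.$$
To compute the last integral, note that
$$\tfrac12(A-A')^2=2+\cos\xi y+\cos\xi y'-2\cos\frac{\xi(y+y')}2-2\cos\frac{\xi(y-y')}2,$$
and that
$$h(u)=\int_0^\infty\big(\cos\xi u-1+\tfrac12u^2\xi^2e^{-\xi}\big)\frac{d\xi}{\xi^3},$$
since both sides vanish to first order at $0$ and have second derivative $\ln|u|$. The terms in $u^2e^{-\xi}$ cancel in the combination \eqref{defE}. Hence $\frac12\int_0^\infty(A-A')^2\xi^{-3}d\xi=E(y,y')$.\qed

\medskip
We apply this along a complex line on which the $x_j$ are imaginary whenever $b$ is. Let $y,t\in\R^m$ with $|t|\leq C$ and $|y|^2\leq CK$, where $K\geq2+\sum_jN_j$. Keeping $p$ fixed, put
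\begin{equation}\label{line}
x_j(b)=\ii y_j+t_jb,\qquad g(b)=Z_N(b,p,x(b)),
\end{equation}
and
$$\delta(\beta)=\min\Big(\frac1L,\ \min_{1\leq j\leq m}\ \min_{k,l\in\Z,\ |k|,|l|\leq K}\big|y_j+(t_j+k)\beta+l/\beta\big|\Big).$$

\begin{lemma}\label{boundary}
If $\delta(\beta)>0$, then
$$\ln|g(\ii\beta)|\leq\cE(y)+C\min(L^2\sqrt K,K)\ln(KL)+C\sqrt K\ln\frac1{\delta(\beta)} .$$
\end{lemma}

\noindent{\it Proof.} The sum \eqref{nek} has at most $e^{C\sqrt K}$ terms, so it suffices to bound one of them. Each of its $O(K)$ linear factors has the form $\ii(u+\zeta)$. Here $u$ is the corresponding real argument of $\ell$ in $\cL(y_j,\vec\lambda_j;y_{j+1},\vec\lambda_{j+1})$ or in $\cL(y_j,\vec\lambda_j;y_j,\vec\lambda_j)$, with $y_0=y_{m+1}=0$. The shift $\zeta\in\C$ collects the contributions of $t$, $p$ and $Q$. It does not depend on the box of the diagram, and $|\zeta|\leq CL$, $|u|\leq CKL$.

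Along a row or a column of $\lambda$, the numbers $\beta(\leg_\nu+1)+\arm_\lambda/\beta$ are monotone, with gaps at least $1/L$. Indeed the arm and the leg both decrease weakly, and one of them decreases strictly. The same holds for the part of $W_\beta(\lambda,\nu)$ indexed by $\nu$. A partition of size at most $K$ is covered by its first $\lfloor\sqrt K\rfloor$ rows and columns. So the factors split into at most $C\sqrt K$ {\it chains}, in each of which $\zeta$ is constant and the $u$ are $1/L$-separated.

In the denominator, $u+\zeta$ is real. For $\sigma=\tau$ it is $\pm(k\beta+l/\beta)$ with $k,l\in\N$ not both zero. For $\sigma\neq\tau$ it is, up to sign, one of the numbers in the definition of $\delta$. Thus $|u+\zeta|\geq\delta$ always, and $|u+\zeta|\geq1/(2L)$ for all but at most one factor in each chain. It follows already that the logarithm of the modulus of the term is at most $CK\ln(KL)+C\sqrt K\ln(1/\delta)$. As $\cE\geq0$, this gives the bound with $K$ in the minimum.

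For the other bound, we replace each $\ln|u+\zeta|$ by $\ell(u)$. Fix a chain and a large constant $C_1$. If $|u|\geq C_1L$, the error is at most $CL/|u|$. By separation, these errors add up to at most $CL^2\ln K$. There are at most $CL^2$ factors with $|u|<C_1L$. For these we have $|\ell(u)|\leq C\ln L$, because $\vartheta$ has bounded density, and $\ln|u+\zeta|\leq C\ln L$. In the denominator we also have the lower bounds just proved. Summing over the chains, the logarithm of the modulus of the term is at most
$$\sum_{j=0}^m\cL(y_j,\vec\lambda_j;y_{j+1},\vec\lambda_{j+1})-\sum_{j=1}^m\cL(y_j,\vec\lambda_j;y_j,\vec\lambda_j)+CL^2\sqrt K\ln(KL)+C\sqrt K\ln\frac1\delta .$$
Since $\vec\lambda_0$ and $\vec\lambda_{m+1}$ are empty, Lemma \ref{square} bounds the first two sums together by $\cE(y)$.\qed

\subsection{From the imaginary axis to the half plane}

\noindent{\it Proof of Proposition \ref{coef}.} Fix $b_0$ in the compact set and a small $\eta>0$, chosen at the end in terms of the fixed data only. Assume first that $|\Re x_j|\leq R+1$ and that
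\begin{equation}\label{good}
|x_j\pm\omega(b_0)|\geq\eta\qquad\text{for all }j\text{ and all }\omega\in\Lambda .
\end{equation}
Write $x_j=\ii y_j+t_jb_0$ with $y_j,t_j$ real. Then $|t|\leq C$ and $|y-\Im x|\leq C$. Since $h'(u)=u\ln|u|-u$, we have $\cE(y)=\cE(\Im x)+O(\sqrt K\ln K)$.

The function $g$ of \eqref{line} is rational in $b$, and $g(b_0)=Z_N(b_0,p,x)$. The Poisson--Jensen formula in $\HH$ gives
\begin{equation}\label{PJ}
\ln|g(b_0)|\leq\int_\R\ln|g(\ii\beta)|\,\varpi(d\beta)+\sum_{b_*}\ln\Big|\frac{b_0+\overline{b_*}}{b_0-b_*}\Big|,\qquad\varpi(d\beta)=\frac{\Re b_0\,d\beta}{\pi|\ii\beta-b_0|^2},
\end{equation}
where $b_*$ runs over the poles of $g$ in $\HH$, with multiplicity.

{\it The poles.} By Lemma \ref{kac} they are among the zeros of the functions
$$\psi(b)=(k\pm t_j)b+l/b\pm\ii y_j,\qquad k,l\geq1,\quad kl\leq N_j,$$
each of which has at most two zeros. Since $\Re\psi(b)=(k\pm t_j+l|b|^{-2})\Re b$, a zero $b_*\in\HH$ requires $k<|t_j|\leq C$ and $|b_*|^2\geq l/C$. For large $l$ this gives $|b_0-b_*|\geq\sqrt l/C$. For the remaining bounded values of $l$, we have $|\psi(b_0)|\geq\eta$ by \eqref{good} and $\psi'$ is bounded near $b_0$, so the same inequality holds. The term of $b_*$ in \eqref{PJ} is at most $2\Re b_0/|b_0-b_*|\leq C/\sqrt l$. The sum over the poles is thus at most $C\sqrt K$.

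{\it The boundary integral.} We have $\varpi(d\beta)\leq C\,d\beta/(1+\beta^2)$, hence $\varpi(L>r)\leq C/r$. Splitting at $L=K^{1/4}$, we obtain
$$\int\min(L^2\sqrt K,K)\ln(KL)\,d\varpi\leq CK^{3/4}\ln K .$$
To treat $\delta$, put $\beta=\tan\theta$, so that $\varpi\leq C\,d\theta$ and
$$\big|y_j+(t_j+k)\beta+l/\beta\big|\geq\big|(t_j+k)\sin^2\theta+y_j\sin\theta\cos\theta+l\cos^2\theta\big| .$$
One of the three coefficients on the right has modulus at least $1/C$. This is clear if $l\neq0$, and for $l=0$ it follows from $|\ii y_j+(t_j+k)b_0|\geq\eta$. The right hand side is therefore the modulus of a polynomial of degree at most $2$ in $e^{2\ii\theta}$, with some coefficient bounded below. Factoring this polynomial shows that its modulus is less than $r$ on a set of $\theta$ of measure at most $C\sqrt r$. A union bound gives $\varpi(\delta<r)\leq CK^2\sqrt r$, and so $\int\ln(1/\delta)\,d\varpi\leq C\ln K$.

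By Lemma \ref{boundary} and \eqref{PJ}, we conclude that under \eqref{good}
\begin{equation}\label{almost}
\ln|Z_N(b_0,p,x)|\leq\cE(\Im x)+CK^{3/4}\ln K .
\end{equation}

{\it Removing \eqref{good}.} Let $D=\prod_j\prod_{1\leq k,l\leq k_0}(x_j^2-(kb+l/b)^2)$. Take $k_0$ so large that, by Lemma \ref{kac}, every $DZ_N$ is holomorphic for $|\Re x_j|<R+2$. Since $|D|\leq K^C$, the bound \eqref{almost} also holds for $DZ_N$ under \eqref{good}.

The number of points $\pm\omega(b_0)$, $\omega\in\Lambda$, in the strip $|\Re x|\leq R+2$ is bounded. So if $\eta$ is small enough, every point of the strip $|\Re x|\leq R$ is the center of a circle of radius in $[\frac12,1]$ that stays at distance at least $\eta$ from all of them. Apply the maximum principle on the product of $m$ such circles. Moving $x$ by a bounded amount changes $K$ by a bounded factor and $\cE(\Im x)$ by $O(\sqrt K\ln K)$. The proposition follows.\qed

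\section{Perspectives}

Theorem \ref{main} is a statement about analytic continuation. It does not say that the regularized path integral converges to $G_n$ outside the Seiberg bounds. For instance, when some $\alpha_i>Q$ that limit is zero \cite[Theorem 3.2]{DKRV}, whereas $G_n$ is given by reflection. We have also not identified the value at $\gamma=2$ in Corollary \ref{gamma} with the critical chaos construction of \cite[Section 4.1]{DKRV}.

The proof uses only the linear channel, for which \eqref{nek} is available. Surfaces of genus at least two involve three-point matrix elements with three descendants, and would require an analogue of Lemma \ref{square} for them.

\appendix
\section{Deformation of the contour}

\begin{lemma}\label{contour}
Let $g$ be admissible and let $x$ be one of its internal variables. Suppose that the polar walls involving $x$ are among the {\rm right poles} $x=u$ and the {\rm left poles} $x=-u$, for $u$ in a set $\mathcal U$. Suppose that each $u\in\mathcal U$ has the form $\varphi+\omega$, where $\omega\in Q+\Lambda$ and $\varphi$ is a sum, with signs, of at most $n$ of the other variables. Then $J=\int_\R g|_{x=\ii y}\,dy$ extends from the core to an admissible function. Moreover:
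\begin{itemize}
\item[(i)] Along a wall that is not of the form $u+u'=0$ with $u,u'\in\mathcal U$, the order of the pole of $J$ is at most that of $g$.
\item[(ii)] Let $S$ be a wall not involving $x$ that is not polar for $g$. Suppose that at a generic point of $S$, whenever a right pole meets a left pole, both are simple and no third pole is present. Then $J+2\pi\sum\operatorname{Res}_{x=u}g$ is holomorphic near this point, the sum being over these right poles. In particular $J$ has at most a simple pole along $S$.
\end{itemize}
\end{lemma}

\noindent{\it Proof.} On the core, $\Re u>0$ for all $u\in\mathcal U$. Away from the walls $u+u'=0$ and from the polar walls of $g$ not involving $x$, define $J=-\ii\int_{\mathcal C}g\,dx$. Here $\mathcal C$ is an upward contour, vertical near infinity, with the left poles on its left and the right poles on its right. The value does not depend on the choice of $\mathcal C$, and $\mathcal C$ can be chosen locally constant. This defines a holomorphic extension of $J$.

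Restrict the other variables to a box, on which $|\Re\varphi|\leq R'$ for all $\varphi$, and put $R''=R'+1$. The right poles have real part greater than $-R'$ and the left poles have real part less than $R'$. So we can take $\mathcal C$ inside the strip $|\Re x|<R''$. Near the closure of this strip, write
$$g=\frac{g_0}{D\,A_+A_-},\qquad A_+=\prod(x-u),\qquad A_-=\prod(x+u').$$
The products are finite, $D$ collects the polar walls not involving $x$ with their exact orders, and $g_0$ is holomorphic with Gaussian decay.

The resultant $\rho=\prod(u+u')$ of $A_+$ and $A_-$ can be written $\rho=B_+A_++B_-A_-$, where $B_\pm$ are polynomials in $x$ and the $u,u'$. Shifting the contour separately in the two resulting terms gives
$$\ii\rho DJ=\int_{R''+\ii\R}\frac{g_0B_+}{A_-}\,dx+\int_{-R''+\ii\R}\frac{g_0B_-}{A_+}\,dx .$$
The denominators have modulus at least $1$ on these lines. So the right hand side is holomorphic on the whole box, with Gaussian decay in the remaining internal variables. Each factor $u+u'$ is either the equation of a wall or a function of $b$ alone whose real part is bounded below by a positive constant. This proves admissibility and (i).

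For (ii), move $\mathcal C$ across the finitely many right poles that meet a left pole. The new contour is not pinched, so its integral is holomorphic near the point. Each residue picked up is a holomorphic function divided by $u+u'$, which is a constant multiple of the equation of $S$.\qed

\end{document}
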